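\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{quest*}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BDiff}{\mathrm{BDiff}}
\newcommand{\BdDiff}{\mathrm{BDiff}^{\delta}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\BG}{\mathrm{B}\Gamma}
\newcommand{\FG}{\overline{\mathrm{B}\Gamma}}
\newcommand{\BD}[1]{\overline{\mathrm{BDiff}_c(#1)}}
\newcommand{\Sect}{\mathrm{Sect}_c}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator*{\holim}{holim}

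\title{On flat manifold bundles and a uniform Mather--Thurston theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Haefliger--Thurston's conjecture predicts that manifold bundles over low dimensional bases are bordant to flat ones. For three dimensional bases, Nariman proved this rationally, under a restriction on the dimension of the fiber. We show that a single bordism, depending only on the base, makes every oriented bundle flat, for all closed fibers of dimension at least five. Over a hyperbolic rational homology sphere, a single finite cover does the same for all $\Diff_0(M)$-bundles. Both results come from a uniform version of Mather--Thurston's theorem that holds in all degrees.
\end{abstract}

\maketitle

\section{Introduction}
Haefliger's space $\BG_n^+$ classifies transversely oriented smooth Haefliger structures of codimension $n$ (\cite{Ha}). Taking the normal bundle defines a map
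\[
\nu\colon \BG_n^+\to \mathrm{BGL}_n^+(\bR)\simeq\BSO_n .
\]
Thurston (\cite{Th}) proved that its homotopy fiber $\FG_n$ is $(n+1)$-connected, and he and Haefliger expected it to be $2n$-connected. Mather--Thurston's theory turns this expectation into a statement about bundles. Let $M$ be a closed connected oriented manifold. Write $\Diff(M)$ for its group of orientation preserving $C^\infty$-diffeomorphisms and $\Diff_0(M)$ for the identity component. A superscript $\delta$ indicates the discrete topology. An $M$-bundle is \emph{flat} if its classifying map lifts, up to homotopy, along
\[
\eta\colon\BdDiff(M)\to\BDiff(M).
\]

\begin{conj}[Haefliger--Thurston]\label{HT}
On integral homology, $\eta$ is bijective through degree $\dim M$ and surjective in degree $\dim M+1$.
\end{conj}

Surjectivity in degrees at most two follows from Thurston's theorem. The main result of \cite{N} concerns the next degree.

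\begin{thm}[Nariman]\label{Nar}
If $\dim M\not\equiv1\bmod 4$, then $\eta$ maps $H_3(\BdDiff_0(M);\bQ)$ onto $H_3(\BDiff_0(M);\bQ)$.
\end{thm}

So a multiple of any $\Diff_0(M)$-bundle over a closed oriented $3$-manifold is bordant to a flat bundle. The bordism depends on the bundle, and even Conjecture \ref{HT} puts no bound on how complicated the new base has to be. We shall see that the new base need not depend on the bundle at all.

\subsection{On the choice of the bordism in degree three}
Let $B$ be a closed connected oriented manifold. A \emph{bordism over $B$} is a compact oriented manifold $V$ with $\partial V=B\sqcup-B'$ and $B'$ connected, together with a retraction $r\colon V\to B$. For any bundle $E\to B$, the pullback $r^*E$ is a bordism from $E$ to a bundle over $B'$. We say that $(V,r)$ \emph{flattens} $E$ if this bundle over $B'$ is flat. The map $r|_{B'}$ has degree one.

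\begin{thm}\label{main}
For every closed connected oriented $3$-manifold $B$, there is one bordism over $B$ that flattens every oriented $M$-bundle over $B$, for every closed connected oriented manifold $M$ of dimension at least $5$.
\end{thm}

No multiple is taken, there is no congruence condition on $\dim M$, and the structure group is all of $\Diff(M)$. The main point is the order of the quantifiers: the bordism is chosen before the fiber and the bundle. Over hyperbolic manifolds, this allows us to replace the bordism by a covering.

\begin{thm}\label{hyp}
Every closed oriented hyperbolic $3$-manifold $B$ has a connected finite cover $\widehat B$ with the following properties, for all closed connected oriented $M$ of dimension at least $5$.
\begin{enumerate}
\item Every $\Diff_0(M)$-bundle over $\widehat B$ that is trivial over the $2$-skeleton is flat. In particular, every class in $H_3(\BDiff_0(M);\bZ)$ is represented by a flat bundle over $\widehat B$.
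\item If $H_1(B;\bQ)=0$, then every $\Diff_0(M)$-bundle over $B$ pulls back to a flat bundle over $\widehat B$.
\end{enumerate}
\end{thm}

\begin{rem}
Some condition on $\dim M$ is needed. Consider the circle bundles over $S^1\times S^2$. Their pullbacks along a degree one map from $B'$ have unbounded Euler numbers on some fixed surface in $B'$. By the Milnor--Wood inequality (\cite{Wo}) they cannot all be flat. Without uniformity, we obtain the integral form of Theorem \ref{Nar} in every dimension along the way (Proposition \ref{formal}).
\end{rem}

\subsection{On the choice of the bordism in higher degrees}
Applying the plus construction to the fibers of $\eta$ gives a factorization
\[
\BdDiff(M)\to\cB(M)\to\BDiff(M),
\]
in which the first map has acyclic homotopy fiber. Call a bundle \emph{formally flat} if its classifying map lifts to $\cB(M)$. By the equivariant form of Mather--Thurston's theorem (\cite{N17}), this says that the vertical tangent bundle is the normal bundle of a Haefliger structure on the total space. We shall not use that description. Each formally flat bundle is bordant to a flat one, and we prove that this happens uniformly.

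\begin{thm}\label{uniform}
For every closed connected oriented manifold $B$, of any positive dimension, there is one bordism over $B$ that flattens every formally flat $M$-bundle over $B$, for every closed connected oriented $M$ of dimension at least $5$.
\end{thm}

If $\FG_n$ is $2n$-connected, then all bundles with $n$-dimensional fiber over bases of dimension at most $n+1$ are formally flat. So for $n\geq5$ the conjectured connectivity would automatically give a uniform statement as well.

The acyclic fiber above makes sense for any manifold $U$ without boundary, using compactly supported diffeomorphisms. We denote it by $F(U)$ (see Section \ref{back}). Infinite products of acyclic spaces need not be acyclic, and Theorem \ref{uniform} rests on the following fact.

\begin{thm}\label{product}
For any family $(U_\lambda)$ of manifolds without boundary, each of dimension at least $5$, the space $\prod_\lambda F(U_\lambda)$ is acyclic over $\bZ$.
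\end{thm}

The closest earlier results are for two dimensional bases. Burago--Ivanov--Polterovich (\cite{BIP}) and Tsuboi (\cite{Ts08,Ts12}) proved that $\Diff_0(M)$ is uniformly perfect when $\dim M\neq2,4$. Mann (\cite{Mann}) realized all Euler numbers by flat topological bundles, with certain Seifert fibered $3$-manifolds as fibers, over a surface of genus three. In higher degrees, Freedman (\cite{Fr}) and Meigniez (\cite{Me}) control the structure of the bordism for one bundle at a time. Failures of Milnor--Wood inequalities for sphere and Euclidean bundles were obtained from bounded cohomology in \cite{MN,FMN}. Such arguments concern real cycles and do not produce a fixed base.

We borrow several ideas. Displacing a spine, and using the Whitney trick in the middle dimension, come from \cite{BIP,Ts08,Ts12}. Resolving a diffeomorphism group by germs in general position comes from \cite{MN}. Theorem \ref{product} is modeled on Carlsson's theorem that algebraic $K$-theory commutes with infinite products (\cite{Ca}). The main outside inputs are the theorems of Mather and Thurston, the multiple disjunction theorem of Goodwillie--Klein (\cite{GK}), and, for Theorem \ref{hyp}, the virtual domination theorem of Liu--Sun (\cite{LS}).

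\section{Making all bundles over a $3$-manifold flat by one bordism}

\subsection{Background}\label{back}
We do homotopy theory with Kan complexes, passing to singular complexes when needed. Thus arbitrary products preserve homotopies, weak equivalences and homotopy fibers. Homology has integer coefficients unless indicated. A space is \emph{$k$-acyclic} if it is nonempty and its reduced homology vanishes in degrees at most $k$.

Let $U$ be an $n$-manifold without boundary. Let $G(U)$ be the simplicial group whose $q$-simplices are smooth $\Delta^q$-families, supported in one compact set, of diffeomorphisms compactly isotopic to the identity. Let $G(U)^\delta$ be its group of vertices, and put
\[
\BD U=G(U)/G(U)^\delta .
\]
A $q$-simplex of this space is a foliation of $\Delta^q\times U$ that is transverse to the fibers and horizontal outside a compact set. For $U=M$ it is the homotopy fiber of $\eta$.

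Let $\Sect(U)$ be the space of lifts of the tangent bundle of $U$ to the (unoriented) Haefliger space $\BG_n$ that agree outside a compact set with the lift given by the foliation by points. It is the space of compactly supported sections of a fibration over $U$ with fiber $\FG_n$.

\begin{thm}[Mather, Thurston; see \cite{Th,Ma,McD}]\label{MT}
Regarding a foliation as a Haefliger structure defines a homology isomorphism $\BD U\to\Sect(U)$, natural for open inclusions. The space $\FG_n$ is $(n+1)$-connected.
\end{thm}

It follows that $\Sect(U)$ is simply connected and is the plus construction of $\BD U$. We define $F(U)$ to be the homotopy fiber of $\BD U\to\Sect(U)$. It is acyclic. The functor $F$ takes increasing unions of open sets to homotopy colimits, because both spaces in its definition do.

For a fibration whose fibers are of the form $\BD U$, we shall apply the plus construction fiberwise, in a way that is natural in the fibration. One can use the fiberwise $\bZ$-completion of \cite[Chapter I]{BK}. This defines $\cB(M)$, and the homotopy fiber of $\BdDiff(M)\to\cB(M)$ is $F(M)$.

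\subsection{Proof of Theorem \ref{uniform}}
We assume Theorem \ref{product}, which is proved in Section \ref{sec:product}.

Choose one $M$ in each oriented diffeomorphism class of dimension at least $5$, and one map $B\to\cB(M)$ in each homotopy class. Index these choices by $\lambda$. Make $\BdDiff(M_\lambda)\to\cB(M_\lambda)$ into a fibration and pull it back to a fibration $B_\lambda\to B$. Let $\widetilde B$ be the fiber product of all the $B_\lambda$ over $B$.

The fiber of $\widetilde B\to B$ is $\prod_\lambda F(M_\lambda)$, which is acyclic. Hence $\widetilde B\to B$ induces an isomorphism on homology, and therefore on oriented bordism. So there is a closed oriented manifold $B'$ with a map to $\widetilde B$ whose composite to $B$ is bordant to the identity of $B$. Since $\widetilde B$ is connected, we may take $B'$ connected. This gives a bordism $(V,r)$ over $B$. For each $\lambda$, the map $B'\to\widetilde B\to\BdDiff(M_\lambda)$ is a flat structure on the pullback of the corresponding bundle. Every formally flat bundle occurs for some $\lambda$.\qed

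\subsection{Proof of Theorem \ref{main}}
It remains to show that bundles over $3$-manifolds are formally flat. We follow the reduction in \cite[Section 2.2]{N}, which leads to a question about $\nu$ in degree $n+3$. The use of finite subgroups in the next proof goes back to Bott--Heitsch (\cite{BH}).

\begin{lem}\label{nu}
For every $n\geq1$, the map $\nu_*\colon H_{n+3}(\BG_n^+)\to H_{n+3}(\BSO_n)$ is surjective.
\end{lem}

\begin{proof}
All torsion in $H_*(\BSO_n)$ has order two (\cite{Br}), so it consists of Bocksteins of mod $2$ classes. The diagonal subgroup $(\bZ/2)^{n-1}$ induces a surjection on mod $2$ homology, and its classifying space maps to $\BG_n^+$ over $\BSO_n$. So the image of $\nu_*$ contains the torsion. This finishes the proof unless $n=4m+1$ with $m\geq1$, which we now assume.

Let $\beta_j\in H_{2j}(\BSO_2)$ be dual to the $j$th power of the Euler class. Modulo torsion, $H^*(\BSO_n)$ is the ring of symmetric polynomials in the squares of the Euler classes of a maximal torus. This is an additive direct summand of the cohomology of the classifying space of the torus. Dually, $H_{4m+4}(\BSO_n)$ is generated modulo torsion by the Whitney sum products
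\[
\beta_{2b_1}\cdots\beta_{2b_t},\qquad b_i\geq1,\quad b_1+\dots+b_t=m+1.
\]
Put $q_1=2$ and $q_b=2b+1$ for $b\geq2$. Then $\sum q_{b_i}\leq n$. Indeed, if all $b_i=1$ the sum is $2m+2$. Otherwise we use that $q_b\leq4b$ for all $b$ and $q_b\leq4b-3$ for $b\geq2$. Taking products of Haefliger structures, it is therefore enough to lift the image of $\beta_{2b}$ in $H_{4b}(\BSO_{q_b})$ to $\BG^+_{q_b}$. For $b=1$ this is possible because $\FG_2$ is $3$-connected.

Let $b\geq2$ and $d=2b-1$. Identify $\bR^d$ with the hyperplane $\sum h_j=1$ in $\bR^{d+1}$. Define $h\colon\bC P^d\to\bR^d$ by $h_j=|z_j|^2$ for $z\in S^{2d+1}$. Choose a partition of unity $(\rho_j)$ on $\bR^d$ subordinate to the sets $\{h_j>0\}$. Given a local section $z$ of the Hopf bundle and branches $\theta_j$ of $\arg z_j$, replace the section by
\[
z\cdot\exp\Big(-i\sum\nolimits_j\rho_j(h)\theta_j\Big).
\]
The terms for which $\theta_j$ is undefined vanish nearby. Two such sections differ by $\exp(2\pi i\sum k_j\rho_j(h))$ with locally constant integers $k_j$. So the transition functions of the Hopf bundle come from a cocycle of germs of functions $\bR^d\to S^1$.

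Fix $w\geq2$ and $N>d$. Let $Q=(S^3\times S^{2N+1})/S^1$, where $S^1$ acts on $S^3\subset\bC^2$ with weights $(1,w)$ and on $S^{2N+1}$ by the Hopf action. The orbits in $S^3$ induce a codimension two foliation of $Q$. It is preserved by the circle that rotates the first coordinate of $\bC^2$. Use this circle to form $P=S^{2d+1}\times_{S^1}Q$.

The local trivializations above, followed by $h$, map open subsets of $P$ to $\bR^d\times Q$. These maps differ by a cocycle of germs of diffeomorphisms preserving the foliation of $\bR^d\times Q$ by the sets $\{\mathrm{point}\}\times\mathrm{leaf}$. Hence $P$ has a Haefliger structure of codimension $d+2=q_b$. Its normal bundle is $\bR^d\oplus\xi$, where $\xi$ comes from the normal bundle of the foliation of $Q$.

The manifold $P$ is the sphere bundle of a sum $L_1\oplus L_2$ of line bundles over $\bC P^d\times\bC P^N$. For suitable generators $y,u$ of the cohomology of the two factors, $c_1(L_1)=y+u$ and $c_1(L_2)=wu$. The bundle $\xi$ is the quotient of $L_1\oplus L_2$ by the trivial complex line spanned by the orbit direction, so $e(\xi)=y+(1+w)u$.

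By the Gysin sequence, $H^{2d+2}(P)$ is the group of forms $f(y,u)$ of degree $d+1$, modulo $y^{d+1}$ and the multiples of $wu(y+u)$. The homomorphism $f\mapsto f(1,-1)-f(1,0)$ is well defined on this group, so it is evaluation on an integral homology class. Its value on $e(\xi)^{2b}$ is $w^{2b}-1$. Thus $(w^{2b}-1)\beta_{2b}$ lifts for every $w\geq2$. No prime $p$ divides all of these integers, as one sees by taking $w=p$. Hence $\beta_{2b}$ lifts.
\end{proof}

\begin{prop}\label{formal}
Let $M$ be a closed connected oriented manifold of any dimension $n\geq1$. Every oriented $M$-bundle over a closed oriented $3$-manifold is formally flat. In particular $\eta$ is surjective on $H_3(-;\bZ)$, both for $\Diff(M)$ and for $\Diff_0(M)$.
\end{prop}

\begin{proof}
By Lemma \ref{nu} and the Serre exact sequence of $\nu$, the map
\[
i\colon\pi_{n+2}(\FG_n)=H_{n+2}(\FG_n)\to H_{n+2}(\BG_n^+)
\]
is injective. Taking the foliated total space of a flat bundle over a surface defines a homomorphism $H_2(\BdDiff(M))\to H_{n+2}(\BG_n^+)$. Consider the composite
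\[
\pi_2(\Sect(M))\cong H_2(\BD M)\to H_2(\BdDiff(M))\to H_{n+2}(\BG_n^+).
\]
It sends a sphere of sections to the class of the adjoint map $S^2\times M\to\BG_n^+$. By obstruction theory, every sphere of sections can be deformed to be supported in a ball of $M$. It is then given by an element $\zeta\in\pi_{n+2}(\FG_n)$, and its image is $i(\zeta)$. So the composite is injective. Therefore $\pi_2(\Sect(M))\to H_2(\cB(M))$ is injective.

We may assume that the base $B$ is connected and has a single $3$-cell. The fiber $\Sect(M)$ of $\cB(M)\to\BDiff(M)$ is simply connected, so the classifying map lifts over the $2$-skeleton. The obstruction to extending this lift is an element of $\pi_2(\Sect(M))$. Its image in $H_2(\cB(M))$ is represented by the lifted attaching map of the $3$-cell. This class is zero because $B$ is orientable. So the obstruction vanishes.

The last assertion follows because three dimensional homology classes are represented by manifolds and $\BdDiff(M)\to\cB(M)$ has acyclic fiber. For $\Diff_0(M)$, pull this map back over the covering $\BDiff_0(M)\to\BDiff(M)$.
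\end{proof}

Theorem \ref{main} follows from Theorem \ref{uniform} and Proposition \ref{formal}.

\subsection{Proof of Theorem \ref{hyp}}
Apply Theorem \ref{main} to $S^3$. We get a closed connected oriented $3$-manifold $N$ and a degree one map $N\to S^3$ along which all the bundles in question become flat. Liu and Sun (\cite{LS}) proved that every closed oriented hyperbolic $3$-manifold has a finite cover with a degree one map onto any prescribed closed oriented $3$-manifold. If $H_1(B;\bQ)=0$, let $B_1$ be the universal abelian cover of $B$, which is finite. Otherwise let $B_1=B$. Choose a finite cover $\widehat B$ of $B_1$ with a degree one map to $N$.

A $\Diff_0(M)$-bundle over $\widehat B$ that is trivial over the $2$-skeleton is pulled back along a degree one map $\widehat B\to S^3$. By Hopf's theorem this map factors through $N$ up to homotopy, so the bundle is flat. Since $\BDiff_0(M)$ is simply connected, all of its third homology is spherical. This proves (1).

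For (2), put $A=\pi_1(\Diff_0(M))$. The obstruction to triviality over the $2$-skeleton lies in $H^2(B;A)=\mathrm{Ext}(H_1(B),A)$. It vanishes on $B_1$ because $H_1(B_1)\to H_1(B)$ is zero. Now apply (1).\qed

\subsection{Further discussion}
We do not prove Conjecture \ref{HT} in degrees above three. Our uniform statements also leave out fibers of dimensions $2$, $3$ and $4$, where Lemmas \ref{discrete} and \ref{disjunction} below are not both available. Finally, we do not know whether the homological hypothesis in Theorem \ref{hyp}(2) is needed.

\begin{quest*}
Does Theorem \ref{main} hold for fibers of dimensions $3$ and $4$? Does Theorem \ref{hyp}(2) hold for all closed hyperbolic $3$-manifolds?
\end{quest*}

\section{Infinite products of the spaces $F(U)$}\label{sec:product}
We first prove Theorem \ref{product} for manifolds whose spine can be displaced from itself. We then reduce the general case to this one by removing the co-cores of the other handles.

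\subsection{Acyclic spaces with a multiplication}
Call a Kan complex $F$ \emph{summable} if it is acyclic and has a vertex $*$ and a map $\mu\colon F\times F\to F$ with the following property. On every finite subcomplex, both $\mu(-,*)$ and $\mu(*,-)$ are homotopic to the inclusion. The homotopies need not fix $*$.

\begin{lem}\label{summable}
Any product of summable complexes is acyclic.
\end{lem}

\begin{proof}
All such products are connected. Let $k\geq1$ and suppose that all of them are $(k-1)$-acyclic. For a family $(F_i)_{i\in I}$ of summable complexes, write $F_I=\prod_{i\in I}F_i$ and $\mathsf H(I)=H_k(F_I)$. We must show that $\mathsf H(I)=0$.

\emph{Step 1: bounded families of chains.}
For an integral chain $c$, let $\|c\|$ be the sum of the absolute values of its coefficients. Let $D_*(I)$ be the complex of families $(c_i\in C_*(F_i))_{i\in I}$ with $\sup_i\|c_i\|<\infty$. The projections give a chain map
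\[
\operatorname*{colim}_{\mathcal P}\ \bigoplus_{S\in\mathcal P}C_*(F_S)\longrightarrow D_*(I),
\]
where $\mathcal P$ runs through the finite partitions of $I$, directed by refinement.

This map is surjective: given a bounded family, partition $I$ according to the list of coefficients of $c_i$. It is injective: given a chain in $F_S$ all of whose projections vanish, partition $S$ according to which of its simplices have the same projection. On each part the chain is then zero. By the K\"unneth theorem and the inductive hypothesis, refining a partition induces an isomorphism on $H_j$ for $1\leq j\leq k$. Thus
\[
H_j(F_I)\cong H_j(D_*(I))\qquad(1\leq j\leq k).
\]
In particular $\mathsf H(I)=\mathsf H(S)\oplus\mathsf H(I\setminus S)$ for $S\subset I$. We write $x|_S$ for the first component of $x$. The inclusion of $\mathsf H(S)$ is induced by inserting base points. On bounded families it is extension by zero.

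The groups $H_j(D_*)$ vanish for $1\leq j<k$ and all families, including families with repeated members. So we can construct chain contractions $h$ of the augmented chain complexes of the $F_i$, through degree $k-1$, with $\|h\tau\|$ bounded independently of $i$ and of the simplex $\tau$. For a vertex, choose an edge joining it to $*$. In each following degree, fill the bounded family of cycles $\tau-h\partial\tau$ indexed by all pairs $(i,\tau)$. For a $k$-chain $c$, put $\bar c=c-h\partial c$. Then $\bar c$ is a cycle, it equals $c$ when $c$ is a cycle, and the norms $\|\bar\tau\|$ for $k$-simplices $\tau$ are uniformly bounded.

\emph{Step 2: ordered sums.}
Define $\mu_L\colon F_i^L\to F_i$ by $\mu_0=*$, $\mu_1=\mathrm{id}$ and
\[
\mu_L(x_1,\dots,x_L)=\mu(\mu_{L-1}(x_1,\dots,x_{L-1}),x_L).
\]
Let $q\colon J\to I$ be a map whose fibers are finite and totally ordered, and set $F_j=F_{q(j)}$. The maps $\mu_{|q^{-1}(i)|}$ give a map $F_J\to F_I$, and hence a homomorphism $q_*\colon\mathsf H(J)\to\mathsf H(I)$. It commutes with restriction to subsets of $I$, and it has two further properties.
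\begin{enumerate}
\item[(a)] For $J'\subset J$, the restriction of $q_*$ to $\mathsf H(J')$ is $(q|_{J'})_*$.
\item[(b)] If the fibers of $q$ have bounded size, then $q_*$ adds the members of a bounded family along each fiber.
\end{enumerate}
For (a), induction on $L$ shows that inserting base points in $\mu_L$ gives a map homotopic, on each finite subcomplex, to the shorter product. These homotopies can be chosen separately for each $i$, because a homology class of a product is carried by a product of finite subcomplexes. For (b), split $J$ into finitely many sets on which $q$ is injective and use (a).

\emph{Step 3: a telescoping sum.}
Let $(z_i)$ be a bounded family of $k$-cycles. Since $F_i$ is acyclic, we can write
\[
z_i=\partial(\sigma_{i,1}+\dots+\sigma_{i,L_i}),
\]
where each $\sigma_{i,l}$ is a simplex with a sign. The numbers $L_i$ need not be bounded. List all the signed faces of these simplices, with repetitions, as $(\tau_a)_{a\in A_i}$, and order $A_i$.

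Define subsets $A_{i,l}\subset A_i$ for $0\leq l\leq L_i$, starting with $A_{i,0}=\emptyset$. To pass from $l-1$ to $l$, add the faces of $\sigma_{i,l}$ one at a time. Whenever the new term is the negative of a term already present, delete that pair. Then
\[
\sum_{a\in A_{i,l}}\tau_a=\partial(\sigma_{i,1}+\dots+\sigma_{i,l}),\qquad
|A_{i,l}\,\triangle\,A_{i,l-1}|\leq k+2,\qquad |A_{i,L_i}|=\|z_i\|.
\]
Let $J=\{(i,l):0\leq l\leq L_i\}$ and $R=\{(i,l,a):a\in A_{i,l}\}$, with the projections $q\colon R\to J$ and $p\colon J\to I$. The bounded family $(\bar\tau_a)$ defines a class in $\mathsf H(R)$. Let $y\in\mathsf H(J)$ be its image under $q_*$. By (b), the restriction of $y$ to $\{l=0\}$ is zero and its restriction to $\{l=L_i\}$ is the class of $(z_i)$.

Put $J^-=\{l<L_i\}$ and $J^+=\{l>0\}$, and identify these sets by $l\mapsto l+1$. We claim that $y|_{J^+}=y|_{J^-}$. Split each of $A_{i,l}$ and $A_{i,l-1}$ into their intersection and the remainder. By (a), the intersections contribute equally to the two classes. By (b), the remainders contribute a difference represented by
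\[
\sum_{a\in A_{i,l}\setminus A_{i,l-1}}\bar\tau_a-\sum_{a\in A_{i,l-1}\setminus A_{i,l}}\bar\tau_a=\overline{\partial\sigma_{i,l}}=\partial\sigma_{i,l}.
\]
This is the boundary of a bounded family, which proves the claim.

The identification of $J^-$ with $J^+$ preserves the order on the fibers of $p$. Hence $p_*(y|_{J^+})=p_*(y|_{J^-})$ by (a). Subtracting each side from $p_*y$ gives $0=[(z_i)]$.
\end{proof}

\begin{lem}\label{thin}
Let $U$ be the interior of a compact $n$-manifold all of whose handles have index less than $n/2$. Then $F(U)$ is summable.
\end{lem}

\begin{proof}
The union of the descending manifolds of a corresponding Morse function is compact, and it is a finite union of submanifolds of dimension less than $n/2$. By general position, some element of $G(U)^\delta$ moves a neighborhood of this set off itself. The downward flow compresses $U$ into this neighborhood. We obtain embeddings $\kappa_1,\kappa_2\colon U\to U$ with disjoint images. By isotopy extension, each agrees on any given compact set with an element of $G(U)^\delta$. Together they define a map
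\[
m\colon\BD U\times\BD U\to\BD U .
\]
Conjugation by $g\in G(U)^\delta$ acts on $G(U)/G(U)^\delta$ as left multiplication by $g$, so it is homotopic to the identity. Hence, for relatively compact open $U'\subset U$, the restriction of $m$ to $\BD{U'}$ on either axis is homotopic to the inclusion.

If $C$ is acyclic, then $\mathrm{Map}(C,\Sect(U))\simeq\Sect(U)$ is simply connected. It follows that $[C,F(U)]\to[C,\BD U]$ is a bijection on free homotopy classes. Taking $C=F(U)\times F(U)$, we lift $m$ to a map $\mu\colon F(U)\times F(U)\to F(U)$. Taking $C=F(U')$, we see that $\mu(-,*)$ and $\mu(*,-)$ become homotopic to the identity after composing with $F(U')\to F(U)$. Every finite subcomplex of $F(U)$ factors up to homotopy through some $F(U')$.
\end{proof}

\subsection{Resolutions by co-cores}
Say that a manifold without boundary has \emph{index at most $d$} if every compact subset lies in the interior of a compact codimension zero submanifold built from handles of index at most $d$. Among manifolds of all dimensions $n\geq5$, consider the classes
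\[
\cU_0\subset\cU_1\subset\cU_2
\]
of manifolds of index less than $n/2$, of index at most $n/2$, and of arbitrary index.

Let $W$ be a compact $n$-manifold, $n\geq5$, with interior $U$. Choose a self-indexing Morse function $f$ whose top level is $\partial W$ if the boundary is nonempty. Choose also a downward gradient-like flow $\varphi_t$. We consider two cases.
\begin{enumerate}
\item[(I)] $W$ is arbitrary, and $d$ is the least integer greater than $n/2$.
\item[(II)] $n$ is even, $f$ has no critical point of index greater than $n/2$, and $d=n/2$.
\end{enumerate}
Put $c=n-d$. Let $K$ be the union of the ascending manifolds of the critical points of index at least $d$. It is a compact finite union of submanifolds of dimension at most $c$, transverse to $\partial W$.

Every compact subset of $U\setminus K$ flows into the sublevel set $\{f<d-\frac12\}$. Hence $U\setminus K$ has index at most $d-1$. So it lies in $\cU_1$ in case (I) and in $\cU_0$ in case (II). The sets $\{x:f(\varphi_tx)\geq d-\frac12\}$ form a basis of neighborhoods of $K$. For generic $t$, such a set is built from a collar on its intersection with $\partial W$ by attaching the dual handles, which have index at most $c$.

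Choose pairwise disjoint sets $K_i$, $i\in\bN$, each the image of $K$ under a diffeomorphism of $W$. In case (I) they exist by general position, since $2c<n$. In case (II), $K$ is a disjoint union of $c$-discs with a tubular neighborhood $K\times\bR^d$. There we take $K_i=K\times\{v_i\}$ for a dense sequence of distinct points $v_i\in\bR^d$.

Write $G=G(U)$. Let $Y_i$ be the quotient of $G$ by the subgroup of families that are the identity near $K_i$. Its simplices are families of germs along $K_i$. We call the image of $K_i$ the \emph{core} of the germ, and $i$ its \emph{label}. For a finite set $S\subset\bN$, let $Y_S\subset\prod_{i\in S}Y_i$ consist of the families whose cores are pairwise disjoint at each parameter value. In particular $Y_\emptyset$ is a point. Let $X_S$ be the set of vertices of $Y_S$. By parametrized isotopy extension, each component of $Y_S$ is a single $G$-orbit, so $Y_S$ is a Kan complex.

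Forgetting germs makes $S\mapsto X_S$ and $S\mapsto Y_S$ into contravariant functors. Any such functor $A$ gives a semi-simplicial object $A_p=\coprod_{|S|=p+1}A_S$, whose faces are numbered by the order of the labels.

\begin{lem}\label{discrete}
Let $(W_\lambda)$ be a family that is entirely in case \textup{(I)} or entirely in case \textup{(II)}. Then the semi-simplicial set $\prod_\lambda X^\lambda_\bullet$ is acyclic.
\end{lem}

\begin{proof}
A simplex of $X_\bullet$ is a tuple of vertices with increasing labels and disjoint cores. A finite subcomplex of the product projects to a finite subcomplex of each factor. We contract these projections by cones in case (I), and by prisms followed by cones in case (II). These constructions have the same combinatorial form in every factor, so they assemble to a contraction in the product.

Fix a finite subcomplex of $X_\bullet$. In case (I), choose a label $j$ larger than all of its labels. Near $\partial W$, the set $K_j$ misses all of its cores. Since $2c<n$, a compactly supported isotopy makes $K_j$ disjoint from them. This gives a cone vertex.

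In case (II) we have $c\geq3$. List the vertices as $x_1,\dots,x_m$, in order of nondecreasing label. If $x_l$ has core $g(K_i)$ with $g\in G^\delta$, then $g(K_j)$ is disjoint from this core for $j\neq i$, and it is close to it when $v_j$ is close to $v_i$. Perturbing such parallel copies, we find vertices $x_1',\dots,x_m'$ with the following properties.
\begin{itemize}
\item Their labels are strictly increasing and larger than all the old labels.
\item Their cores are mutually transverse.
\item The core of $x_l'$ misses that of $x_l$.
\item If the cores of $x_a$ and $x_b$ are disjoint, they remain disjoint when either or both vertices are primed.
\end{itemize}
Thus $x_l\mapsto x_l'$ defines a prism homotopy of the subcomplex in $X_\bullet$.

Choose a still larger label $j$. Perturb $K_j$ to be transverse to the primed cores and to miss their mutual intersection points. Each primed core is isotopic, relative to a neighborhood of $\partial W$, to some $K_i$ with $i\neq j$. So in the universal cover, each lift of a disc of $K_j$ has algebraic intersection number zero with each lift of a disc of a primed core. The intersection points can therefore be paired by null-homotopic Whitney circles that avoid all other intersection points. Since $n\geq6$ and $c+2<n$, these circles bound embedded Whitney discs whose interiors miss all the cores involved. The Whitney trick (\cite[Section 6]{Mi}) now moves $K_j$ off all the primed cores by a compactly supported isotopy. This gives a cone vertex for the primed subcomplex.
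\end{proof}

Call a contravariant functor $A$ from finite subsets of $\bN$ to spaces a \emph{hypercover} if, for every nonempty $S$, the map
\[
A_S\to\holim_{T\subsetneq S}A_T
\]
is surjective on $\pi_0$. We call this map the \emph{gap map} at $S$. Surjectivity on $\pi_0$ is preserved by homotopy base change.

\begin{lem}\label{disjunction}
The functor $Y$ is a hypercover.
\end{lem}

\begin{proof}
For $|S|\leq2$, the target of the gap map is connected and the source is nonempty. Let $|S|=r\geq3$. Choose disjoint neighborhoods $N_i$ of the $K_i$, $i\in S$, of the kind described above. They have handle dimension at most $c$ relative to $N_i\cap\partial W$. For $T\subset S$, let $E_T$ be the space of embeddings of $\bigsqcup_{i\in T}N_i$ in $W$ that are standard near $\partial W$.

Goodwillie and Klein (\cite[Theorem B]{GK}) proved that in this situation, for $n\neq3$, the gap map $E_S\to\holim_{T\subsetneq S}E_T$ is $\big(3-n+r(n-c-2)\big)$-connected. Since $n\geq5$ and $c\leq n/2$, we have
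\[
3-n+r(n-c-2)\geq2n-3c-3\geq0 .
\]
So this map is surjective on $\pi_0$. The same is true for the subspaces $E_T'$ on which each $N_i$ is separately isotopic to the inclusion, because their gap map is the restriction over a union of components. By isotopy extension, $Y_T$ is the filtered colimit of the $E'_T$ as the $N_i$ shrink. Filtered colimits commute with finite homotopy limits, so the lemma follows.
\end{proof}

We now combine the two resolutions. Put $A_S=G\times_{G^\delta}X_S$. Then $A_\emptyset=\BD U$, and $A_S\to A_\emptyset$ is a covering with fiber $X_S$. The map
\[
A_S\to Y_S,\qquad[g,x]\mapsto gx,
\]
is an equivariant map between disjoint unions of $G$-orbits, so it is a Kan fibration. Let $x\in X_S$, let $H\subset G$ be its stabilizer, and for $T\subset S$ let $L_T$ be the union of the cores of $x$ with labels in $T$. The fiber over $x$ is
\[
H/H^\delta=\BD{U\setminus L_S}.
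\]
Let $A_S\to A_S^+\to Y_S$ be the fiberwise plus construction. Using the path fibration of $A_\emptyset^+$, form the homotopy fibers
\[
F_S=\operatorname{hofib}(A_S\to A_\emptyset^+),\qquad Z_S=\operatorname{hofib}(A_S^+\to A_\emptyset^+).
\]
They have the following properties.
\begin{enumerate}
\item[(i)] $F_\emptyset\simeq F(U)$, and $F_S\to F_\emptyset$ is a covering with fiber $X_S$, compatibly with forgetting germs.
\item[(ii)] The homotopy fibers of $F_S\to Z_S$ are those of $A_S\to A_S^+$. So they are spaces $F(U\setminus L_S)$ for various $x\in X_S$.
\end{enumerate}

\begin{lem}\label{Z}
The functor $Z$ is a hypercover, and $Z_\emptyset$ is contractible.
\end{lem}

\begin{proof}
The second claim holds by definition. The gap maps of $Z$ are homotopy base changes of those of $A^+$, so it is enough to show that $A^+$ is a hypercover. For $|S|=1$ this holds because $A_\emptyset^+$ is connected.

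Let $|S|\geq2$ and $x\in X_S$. By Theorem \ref{MT}, the fibers of $A_T^+\to Y_T$ over the images of $x$ form the cube
\[
T\mapsto\Sect(U\setminus L_T),\qquad T\subset S .
\]
This cube is homotopy cartesian. Indeed, take small disjoint compact neighborhoods of the cores $L_{\{i\}}$. The sections that are standard on the neighborhoods indexed by $T$ form the fiber of a restriction fibration. Its total space $\Sect(U)$ does not depend on $T$, and its base is a product over $i\in T$. Both the constant cube and the product cube are homotopy cartesian for $|S|\geq2$, hence so is the cube of fibers. Our cube is the filtered colimit of these cubes as the neighborhoods shrink.

Since this holds for every $x$, the gap map of $A^+$ at $S$ is a homotopy base change of the gap map of $Y$. Now apply Lemma \ref{disjunction}.
\end{proof}

By the homology of a semi-simplicial space we mean the homology of the total complex of its double complex of chains.

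\begin{lem}\label{cone}
Let $(Z^\lambda)$ be a family of hypercovers with each $Z^\lambda_\emptyset$ contractible. Then the semi-simplicial space $\prod_\lambda Z^\lambda_\bullet$ is acyclic.
\end{lem}

\begin{proof}
Working by induction on $|S|$, replace each $Z=Z^\lambda$ by a weakly equivalent functor for which $Z_\emptyset$ is a point and all the maps $Z_S\to\lim_{T\subsetneq S}Z_T$ are Kan fibrations. These limits are then homotopy limits. A Kan fibration that is surjective on $\pi_0$ is surjective on $q$-simplices for every $q$.

Fix $q$, and let $Q$ be a finite subcomplex of the semi-simplicial set $Z_{\bullet,q}$ of $q$-simplices. Choose a label $j$ larger than those in $Q$, and an element of $Z_{\{j\},q}$. We extend this vertex to a cone on $Q$, by induction on dimension. Suppose $x\in Q$ has label set $S$. Then $x$ and the cones on its faces define a $q$-simplex of $\lim_{T\subsetneq S\cup\{j\}}Z_T$. Lift it to $Z_{S\cup\{j\},q}$.

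Applying this to the projections of a finite subcomplex of $\prod_\lambda Z^\lambda_{\bullet,q}$ gives a cone on that subcomplex. So $\prod_\lambda Z^\lambda_{\bullet,q}$ is acyclic for every $q$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{product}}
Let $(*_{k,s})$ be the statement that $\prod_\lambda F(U_\lambda)$ is $k$-acyclic for every family in $\cU_s$. A finite subcomplex of such a product factors up to homotopy through $\prod_\lambda F(U_\lambda')$, where each $U'_\lambda\subset U_\lambda$ is the interior of a compact submanifold with the same bound on the indices of its handles. So it is enough to verify $(*_{k,s})$ for such interiors.

The statement $(*_{0,2})$ holds because each $F(U)$ is connected. The statements $(*_{k,0})$ hold by Lemmas \ref{summable} and \ref{thin}. It remains to prove, for $k\geq1$ and $s=1,2$, that
\[
(*_{k-1,2})\ \text{and}\ (*_{k,s-1})\quad\Longrightarrow\quad(*_{k,s}).
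\]
For $s=2$ we use case (I). For $s=1$, the odd dimensional members of the family already lie in $\cU_0$. By the K\"unneth theorem we may discard them and use case (II).

Consider the map of semi-simplicial spaces
\[
\cF_\bullet=\prod\nolimits_\lambda F^\lambda_\bullet\longrightarrow\cZ_\bullet=\prod\nolimits_\lambda Z^\lambda_\bullet .
\]
By (i), in each internal simplicial degree the fibers of the augmentation $\cF_\bullet\to\prod_\lambda F^\lambda_\emptyset$ are copies of $\prod_\lambda X^\lambda_\bullet$. So by Lemma \ref{discrete}, $\cF_\bullet$ has the homology of $\prod_\lambda F(U_\lambda)$. By Lemmas \ref{Z} and \ref{cone}, $\cZ_\bullet$ is acyclic.

By (ii), the homotopy fibers of $\cF_p\to\cZ_p$ are products $\prod_\lambda F(U_\lambda\setminus L_\lambda)$, where $L_\lambda$ is a union of $p+1$ disjoint cores. For $p=0$, the complement $U_\lambda\setminus L_\lambda$ is diffeomorphic to the complement of the set $K$ chosen for $U_\lambda$, so it lies in $\cU_{s-1}$. These fibers are therefore $k$-acyclic by $(*_{k,s-1})$. For $p\geq1$ the fibers are $(k-1)$-acyclic by $(*_{k-1,2})$. The Serre spectral sequence gives
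\[
H_q(\cZ_p,\cF_p)=0\qquad\text{whenever }p+q\leq k+1 .
\]
Hence $\cF_\bullet\to\cZ_\bullet$ induces an isomorphism on homology through degree $k$. So $\prod_\lambda F(U_\lambda)$ is $k$-acyclic. This completes the induction.\qed

\end{document}
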